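\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\mathrm{GL}}

\title{Local cuts and percolation on one-ended groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

In \emph{Bernoulli percolation} on a connected, locally finite graph $X$, each edge (or, in the site version, each vertex) is kept independently with probability $p$. The components of what remains are called clusters. The \emph{uniqueness threshold} $p_u(X)$ is the infimum of those $p$ for which there is almost surely exactly one infinite cluster. A transitive graph with more than one end has $p_u=1$, and in 1996 Benjamini and Schramm \cite[Question 3]{BS} asked whether $p_u<1$ for transitive graphs with one end. Babson and Benjamini \cite{BB} proved this for Cayley graphs of finitely presented groups. Here we replace finite presentability by a condition on the group ring. This answers the question for all finitely generated linear groups in characteristic zero and all finitely generated left-orderable groups, among others.

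\vspace{2mm}

A group $G$ has a \emph{rank gap} if the von Neumann ranks of the nonzero elements of $\Z G$ are bounded away from zero, see Definition \ref{rankdef}. A \emph{cochain} on a graph is a function on oriented edges that changes sign when an edge is reversed. It is a \emph{coboundary} if it has the form $d\psi(x,y)=\psi(y)-\psi(x)$. The distance between two edges is the least distance between their endpoints, and $N_r(Q)$ is the set of edges within distance $r$ of an edge set $Q$. A set of edges is \emph{$r$-connected} if any two of its members are linked by a sequence in the set whose consecutive terms are at distance at most $r$. Its maximal $r$-connected subsets are its \emph{$r$-components}.

\begin{theo}\label{main}
Let $X$ be a Cayley graph of a finitely generated group with a rank gap. Then there is an integer $r\geq 1$ with the following properties.
\begin{enumerate}
\item A finitely supported integer cochain that sums to zero along every closed path of length at most $r$ is a coboundary.
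\item If $Q$ is a finite set of edges, and $\gamma$ is a path whose endpoints lie in the same component of $X\setminus Q$, then these endpoints are joined by a path in $(\gamma\cup N_r(Q))\setminus Q$.
\item Every finite minimal cutset of $X$ is $r$-connected.
\end{enumerate}
\end{theo}

A \emph{minimal cutset} is a set of edges whose removal disconnects $X$ and which is minimal with this property. Part (2) says that a finite obstacle which can be avoided at all can be avoided by staying close to it. For $p$ near $1$, the edges deleted by percolation form finite obstacles that are far from one another, and we obtain the following.

\begin{cor}\label{pu}
Let $G$ be a finitely generated one-ended group with a rank gap. Then every Cayley graph of $G$ has $p_u<1$, for both bond and site percolation. In particular, this holds if $G$ is finitely generated and one-ended and has a finite index subgroup that embeds in
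\begin{enumerate}
\item $\GL_d(K)$, for some field $K$ of characteristic zero, or
\item a left-orderable group, or
\item a countable group whose finite subgroups have bounded order and which satisfies the strong Atiyah conjecture over $\Q$.
\end{enumerate}
\end{cor}

This does not decide the question of Benjamini and Schramm for every group. Groups with finite subgroups of unbounded order never have a rank gap, and we do not treat transitive graphs other than Cayley graphs. Some hypothesis is needed in Theorem \ref{main}, since Tim\'ar \cite{Timar} showed that (3) fails for the lamplighter group $(\Z/2\Z)\wr\Z$.

\subsection{Background, definitions and applications}\label{background}
A positive answer to the question is stated as a conjecture in the survey of Lyons \cite{Lyons}. Tim\'ar \cite{Timar} gave a short proof of the Babson--Benjamini theorem, which only requires the cycle space to be generated by cycles of bounded length. The inequality $p_u<1$ is also known for infinite Kazhdan groups and wreath products with finite lamp groups \cite{LS}, for products of infinite transitive graphs \cite{HPS}, for one-ended amenable transitive graphs \cite{BK,DGRSY}, and for graphs of large internal isoperimetric dimension \cite{HT}. See \cite{HP} for a recent account.

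The groups in Corollary \ref{pu} can have essential relations of arbitrary length. For example, the kernels in Rips's construction \cite{Rips} are linear by \cite{Wise,Agol}. Among them are one-ended groups that are not finitely presentable, amenable or Kazhdan, and that contain no product of two infinite groups. Fisher and Ng \cite{FN} show that mapping class groups and $\mathrm{Out}(F_n)$ have torsion-free finite index subgroups satisfying the strong Atiyah conjecture, so the corollary also covers all their finitely generated one-ended subgroups. For nonamenable groups, the recent preprint \cite{OAI} proves $p_c<p_u$ for bond percolation, where $p_c$ is the threshold for the existence of infinite clusters. So for the nonamenable groups in Corollary \ref{pu}, each of the three phases (no infinite cluster, infinitely many, exactly one) occupies an interval of positive length.

\vspace{2mm}

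We now define the rank. Let $G$ be a countable group acting freely on a countable set $Y$. A sum over $Y/G$ will mean a sum over orbit representatives. We write $P_V$ for the orthogonal projection onto a closed subspace $V\subset \ell^2(Y)$, and $\delta_y$ for the indicator function of $y$.

\begin{definition}\label{rankdef}
The \emph{dimension} of a closed $G$-invariant subspace $V\subset\ell^2(Y)$ is
\[
\dim_G V=\sum_{y\in Y/G}\|P_V\delta_y\|^2 .
\]
The \emph{rank} $\rk_G\alpha$ of $\alpha\in\Z G$ is the dimension of the closed span of the left translates of $\alpha$ in $\ell^2(G)$. We say $G$ has a \emph{rank gap} if there is $c>0$ such that $\rk_G\alpha\geq c$ for all nonzero $\alpha\in \Z G$.
\end{definition}

A nonzero subspace has positive dimension, so the content of the definition is that $c$ is uniform. The sum of the elements of a finite subgroup $H$ has rank $1/|H|$.

If $G$ acts freely on countable sets $Y$ and $Y'$, and $f:Y\times Y'\to[0,\infty)$ is invariant under the diagonal action, then
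\begin{equation}\label{MTP}
\sum_{y\in Y/G}\ \sum_{y'\in Y'} f(y,y')=\sum_{y'\in Y'/G}\ \sum_{y\in Y} f(y,y'),
\end{equation}
because both sides count each orbit in $Y\times Y'$ once. This is the \emph{mass transport principle} of \cite{Haggstrom,BLPS}. One regards $f(y,y')$ as mass sent from $y$ to $y'$.

Our proof resembles the use of this principle by Biringer and Raimbault \cite{BR} to classify the ends of unimodular random manifolds. They consider a bounded set that separates the manifold in an exceptional way, and rule it out with a transport for which one side of the identity is bounded and the other is infinite. We consider sets that only appear to separate. A finitely supported cochain that vanishes on short loops, but not on all loops, is a false cut: it looks like a cut until some long loop exposes it. If one loop exposes a new false cut, so does each of its translates. We construct a transport from edges to loops in which an edge sends at most one unit of mass, while each such loop receives at least $c$. Only finitely many orbits of loops can therefore expose anything new.

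Two ideas come from elsewhere. Linnell \cite{LinnellAcc} used von Neumann dimension to bound the complexity of genuine cuts in his accessibility theorem, and Kropholler, Linnell and L\"uck \cite{KLL} used the Atiyah conjecture to obtain a finiteness statement for groups of homological dimension one. Also, the passage from (1) to (2), (3) and percolation adapts the arguments of \cite{BB,Timar}. What is new is that (1) holds with no assumption on the relations of $G$.

\vspace{2mm}

The percolation argument needs neither independence nor invariance, and it also controls distances in the infinite cluster. We write $d$ for the metric on $X$ and $d_F$ for the path metric on $X\setminus F$, which may be infinite.

\begin{theo}[Sparse obstacles]\label{sparse}
Let $X$ be a Cayley graph of a finitely generated one-ended group with a rank gap. There are $\epsilon,C>0$ such that the following holds. Suppose $F$ is a random set of edges with
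\begin{equation}\label{peierls}
\Prob(Q\subset F)\leq \epsilon^{|Q|}\quad\text{for every finite set of edges }Q .
\end{equation}
Then almost surely $X\setminus F$ has exactly one infinite component. Moreover, for all vertices $x,y$ and all integers $m\geq d(x,y)$,
\[
\Prob\big(Cm<d_F(x,y)<\infty\big)\leq 2^{-m}.
\]
\end{theo}

For instance, the closed edges of the free or wired random-cluster model with $q\geq1$ satisfy \eqref{peierls} as soon as $q(1-p)\leq\epsilon$. Both models then have a unique infinite cluster.

Theorem \ref{main} also has a purely geometric application. Let $Q$ be the set of edges with an endpoint at distance less than $n$ from the identity, and apply (2) to paths through the identity. It follows that two vertices on the sphere of radius $n$ that can be joined outside the open ball can be joined within the shell between radii $n$ and $n+r+1$. For one-ended finitely presented groups this connectedness of spheres is due to Gournay \cite{Gournay}.

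\section{Rank gaps, sparse obstacles and the proof of Corollary \ref{pu}}

In this section we show that the groups listed in Corollary \ref{pu} have rank gaps, and we deduce the percolation statements from Theorem \ref{main}. All our transports come from the following lemma, which is the usual proof that von Neumann dimension is additive, see \cite[Chapter 1]{Luck}.

\begin{lem}[Transport along an operator]\label{transport}
Let $G$ act freely on countable sets $Y$ and $Y'$, let $V\subset\ell^2(Y)$ be a closed invariant subspace, and let $T:V\to\ell^2(Y')$ be bounded and equivariant. Put $W=V\ominus\ker T$ and $W'=\overline{T(V)}$. Then there is an invariant function $f:Y\times Y'\to[0,\infty)$ with
\[
\sum_{y'\in Y'}f(y,y')=\|P_W\delta_y\|^2,\qquad \sum_{y\in Y}f(y,y')=\|P_{W'}\delta_{y'}\|^2 .
\]
In particular, $\dim_G W'=\dim_G W\leq\dim_G V$.
\end{lem}

\begin{proof}
Let $U$ be the partial isometry in the polar decomposition of $TP_V$. Then $U^*U=P_W$ and $UU^*=P_{W'}$, and $U$ is equivariant because the decomposition is unique. Set $f(y,y')=|\langle U\delta_y,\delta_{y'}\rangle|^2$. By Parseval's identity, the two sums are $\|U\delta_y\|^2$ and $\|U^*\delta_{y'}\|^2$. The last assertion is \eqref{MTP}.
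\end{proof}

Part (3) of the next lemma is a version of a theorem of Linnell \cite{LinnellZD}.

\begin{lem}[Permanence]\label{permanence}
Let $H$ be a subgroup of a countable group $G$.
\begin{enumerate}
\item If $G$ has a rank gap, so does $H$.
\item If $H$ has a rank gap and has finite index, then $G$ has a rank gap.
\item If $H$ has a rank gap and is normal, and $G/H$ is left-orderable, then $G$ has a rank gap.
\end{enumerate}
\end{lem}

\begin{proof}
For $\alpha\in\Z H$, the closed span of the $G$-translates of $\alpha$ is the orthogonal sum, over the cosets $gH$, of the translates by $g$ of the closed span of its $H$-translates. Hence $\rk_G\alpha=\rk_H\alpha$, which gives (1).

Now let $c$ be a rank gap for $H$, let $\alpha\in\Z G$ be nonzero, and let $V$ be the closed span of its translates. We are free to replace $\alpha$ by a translate. Let $R:\ell^2(G)\to\ell^2(H)$ be the restriction map, which is $H$-equivariant.

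For (2), translate $\alpha$ so that $R\alpha\neq0$. Then $R(V)$ contains the $H$-translates of $R\alpha$, so $\dim_HV\geq c$ by Lemma \ref{transport}. Since $\|P_V\delta_g\|$ does not depend on $g$, we have $\dim_HV=[G:H]\dim_GV$. Thus $\rk_G\alpha\geq c/[G:H]$.

For (3), fix a left-invariant total order on $G/H$. Translate $\alpha$ so that the largest coset meeting its support is $H$. Then $R\alpha\neq 0$, and the largest coset meeting the support of $g\alpha$ is $gH$. For $u\in G/H$, let $V_{\leq u}$ and $V_{<u}$ be the closed spans of the $g\alpha$ with $gH\leq u$ and with $gH<u$ respectively, and put $W_u=V_{\leq u}\ominus V_{<u}$. These are pairwise orthogonal subspaces of $V$, and $gW_u=W_{gu}$. The map $R$ vanishes on $V_{<H}$, so $R(W_H)=R(V_{\leq H})$ contains the $H$-translates of $R\alpha$. By Lemma \ref{transport}, $\dim_HW_H\geq c$. Letting $t$ run over representatives of the cosets $Ht$, we get
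\[
\rk_G\alpha\ \geq\ \sum_{u\in G/H}\|P_{W_u}\delta_1\|^2=\sum_t\|P_{W_H}\delta_t\|^2=\dim_HW_H\ \geq\ c.\qedhere
\]
\end{proof}

\begin{lem}[Examples]\label{examples}
The following groups have rank gaps:
\begin{enumerate}
\item finitely generated subgroups of $\GL_d(K)$, where $K$ has characteristic zero,
\item countable left-orderable groups,
\item countable groups whose finite subgroups have bounded order and which satisfy the strong Atiyah conjecture over $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we use two published results. In this proof, $p$ denotes a prime.
\begin{itemize}
\item Cassels \cite{Cassels}: given a finitely generated field of characteristic zero and finitely many nonzero elements of it, there are infinitely many $p$ for which the field embeds in $\Q_p$ with these elements mapping to units of $\Z_p$.
\item Farkas and Linnell \cite[Theorem 1.1]{FL}: if $p$ is odd and $\Gamma$ is the kernel of $\GL_d(\Z_p)\to\GL_d(\Z/p\Z)$, regarded as a discrete group, then $\Q\Gamma$ lies in a division subring of the algebra of operators affiliated with the von Neumann algebra of $\Gamma$.
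\end{itemize}
Apply the first result to the field generated by the entries of a finite symmetric generating set of $G$, and to the nonzero entries. This embeds $G$ in $\GL_d(\Z_p)$ for an odd $p$, and $H=G\cap\Gamma$ has finite index in $G$. By the second result, left convolution by a nonzero element of $\Z\Gamma$ is injective on $\ell^2(\Gamma)$. Inverting group elements shows that the same holds for right convolution. So for nonzero $\alpha\in\Z H$, the map $\xi\mapsto\xi\alpha$ is an injective equivariant operator on $\ell^2(H)$. The closure of its image is the closed span of the translates of $\alpha$, so Lemma \ref{transport} gives $\rk_H\alpha=1$. Now apply Lemma \ref{permanence} (2).

Part (2) is Lemma \ref{permanence} (3) with $H$ trivial.

For (3), let $m$ be the least common multiple of the orders of the finite subgroups. The strong Atiyah conjecture over $\Q$ states that, for every matrix over $\Q G$, the kernel of the associated operator on $\ell^2(G)^n$ has dimension in $\frac1m\Z$, see \cite[Chapter 10]{Luck}. By Lemma \ref{transport} the same is true of the closure of its image. Hence the rank of a nonzero element of $\Z G$, being positive, is at least $1/m$.
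\end{proof}

We turn to percolation, assuming Theorem \ref{main} for the rest of this section.

\begin{proof}[Proof of Theorem \ref{sparse}]
Take $r$ from Theorem \ref{main}, and let $D\geq2$ bound the number of edges within distance $r$ of a given edge. Put
\[
\epsilon=\frac1{16D^4},\qquad C=D+1 .
\]
At most $D^{2k}$ sets of $k$ edges are $r$-connected and contain a given edge, since each such set is traced by a depth-first walk of at most $2k$ steps. So by \eqref{peierls}, for every edge $e$,
\begin{equation}\label{tail}
\Prob(e\text{ lies in an $r$-component of $F$ with at least $k$ edges})\leq (D^2\epsilon)^k\leq 2^{-k}.
\end{equation}
In particular, almost surely all $r$-components of $F$ are finite. We work on this event.

\emph{There is at most one infinite component.} Let $x\neq y$ be vertices, let $\gamma$ be a geodesic between them, and let $Q$ be the union of the $r$-components of $F$ that contain an edge of $\gamma$. Then $Q$ is finite, and every edge of $F$ in $\gamma\cup N_r(Q)$ belongs to $Q$. Theorem \ref{main} (2) therefore gives:
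\begin{itemize}
\item[$(*)$] if $x$ and $y$ lie in the same component of $X\setminus Q$, then they are joined by a path in $\gamma\cup N_r(Q)$ that avoids $F$.
\end{itemize}
If $x$ and $y$ lie in infinite components of $X\setminus F$, they also lie in infinite components of $X\setminus Q$. As $X$ has one end, there is only one of the latter. So $x$ and $y$ are joined in $X\setminus F$.

\emph{The distance estimate.} Let $m\geq d(x,y)\geq1$. If $d_F(x,y)<\infty$, then $(*)$ applies and gives $d_F(x,y)\leq d(x,y)+D|Q|$, which is at most $Cm$ when $|Q|<m$. It remains to bound the probability that $|Q|\geq m$.

Suppose $|Q|=k\geq m$. The set $Q\cup\gamma$ is $r$-connected, has at most $2k$ edges and contains the first edge of $\gamma$, so there are at most $2D^{4k}$ possibilities for it. There are at most $2^k$ possibilities for $Q\cap\gamma$, and these two sets determine $Q$. Hence
\[
\Prob(|Q|\geq m)\leq\sum_{k\geq m}(4D^4\epsilon)^k=\sum_{k\geq m}4^{-k}\leq2^{-m}.
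\]

\emph{There is an infinite component.} Fix a bi-infinite geodesic $(v_n)_{n\in\Z}$, and let $e_n$ be the edge from $v_n$ to $v_{n+1}$. By \eqref{tail} and the Borel--Cantelli lemma, almost surely there are only finitely many $j>0$ such that $e_j$ lies in an $r$-component of $F$ with at least $j/(r+1)$ edges.

Suppose that all components of $X\setminus F$ are finite. Given $n>0$, let $K$ be the union of the components that meet $\{v_0,\dots,v_n\}$. This is a finite set of vertices, and it is connected in $X$. Deleting it from $X$ leaves a unique infinite component $W$. Both $W$ and its complement are connected, so the set $\Pi$ of edges between them is a minimal cutset. Every edge of $\Pi$ leaves $K$, so $\Pi$ is a finite subset of $F$. It is $r$-connected by Theorem \ref{main} (3).

Both rays of the geodesic eventually lie in $W$. So $\Pi$ contains an edge $e_j$ with $j\geq n$ and an edge $e_i$ with $i<0$. These edges are at distance at least $j$, which forces $|\Pi|\geq j/(r+1)$. Since $n$ was arbitrary, this happens for infinitely many $j$, an event of probability zero.
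\end{proof}

\begin{proof}[Proof of Corollary \ref{pu}]
The groups in (1) -- (3) have rank gaps by Lemmas \ref{permanence} and \ref{examples}. Here we use that a finite index subgroup of a finitely generated group is finitely generated.

For bond percolation, let $F$ be the set of deleted edges. Then \eqref{peierls} holds when $1-p\leq\epsilon$. For site percolation, let $F$ be the set of edges with a deleted endpoint. If $X$ has degree $\Delta$, any finite edge set $Q$ contains at least $|Q|/(2\Delta)$ edges with pairwise disjoint endpoints. So for $p\geq1/2$,
\[
\Prob(Q\subset F)\leq\big(2(1-p)\big)^{|Q|/(2\Delta)},
\]
and again \eqref{peierls} holds for $p$ close to $1$. In both cases the infinite clusters are the infinite components of $X\setminus F$, and Theorem \ref{sparse} applies.
\end{proof}

\section{The proof of Theorem \ref{main}}

Let $G$ be a group with rank gap $c$, and let $X$ be its Cayley graph for a finite symmetric generating set $S$. The group acts freely on the set $Y=G\times S$ of oriented edges, with $|S|$ orbits. We regard finitely supported cochains as elements of $\ell^2(Y)$, and write $\varphi(\gamma)$ for the sum of a cochain $\varphi$ along a path $\gamma$. Part (1) of the theorem is the mass transport argument, and the other two parts follow from it.

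\begin{lem}\label{local}
There is an integer $r\geq1$ such that every finitely supported integer cochain that vanishes on all closed paths of length at most $r$ is a coboundary.
\end{lem}

\begin{proof}
List the closed paths that start at the identity as $\gamma_1,\gamma_2,\ldots$, and for $n\geq0$ let $A_n$ be the set of finitely supported integer cochains $\varphi$ with
\[
\varphi(g\gamma_i)=0\quad\text{for all }g\in G\text{ and }i\leq n .
\]
The sets $A_0\supset A_1\supset\cdots$ are $G$-invariant. Call $n\geq1$ \emph{essential} if $A_n\neq A_{n-1}$. We will show that there are at most $|S|/c$ essential indices.

Let $V_n\subset\ell^2(Y)$ be the closed linear span of $A_n$, and for $n\geq 1$ define
\[
T_n:V_{n-1}\longrightarrow\ell^2(G),\qquad (T_n\varphi)(g)=\varphi(g\gamma_n).
\]
This map is equivariant. Since $G$ acts freely on $Y$, it is bounded, with norm at most the length of $\gamma_n$. Let $f_n:Y\times G\to[0,\infty)$ be the function given by Lemma \ref{transport}. We think of $f_n(e,g)$ as the mass that the edge $e$ sends to the loop $g\gamma_n$.

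\begin{claim}\label{out}
For every oriented edge $e$, we have $\sum_n\sum_{g\in G}f_n(e,g)\leq1$.
\end{claim}

\begin{proof}
Put $W_n=V_{n-1}\ominus\ker T_n$. As $T_n$ is continuous and vanishes on $A_n$, it vanishes on $V_n$, so $W_n$ is orthogonal to $V_n$. For $m>n$ we have $W_m\subset V_{m-1}\subset V_n$. The spaces $W_n$ are therefore pairwise orthogonal, and
\[
\sum_n\sum_{g\in G}f_n(e,g)=\sum_n\|P_{W_n}\delta_e\|^2\leq\|\delta_e\|^2=1.\qedhere
\]
\end{proof}

\begin{claim}\label{in}
If $n$ is essential, then $\sum_{e\in Y}f_n(e,1)\geq c$.
\end{claim}

\begin{proof}
Choose $\varphi\in A_{n-1}\setminus A_n$, and put $\alpha=T_n\varphi$. Then $\alpha$ is nonzero and integer valued. It is finitely supported, because only finitely many translates of $\gamma_n$ meet the support of $\varphi$. So $\alpha$ is a nonzero element of $\Z G$. The invariant subspace $W'=\overline{T_n(V_{n-1})}$ contains $\alpha$, and hence all its translates. Thus
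\[
\sum_{e\in Y}f_n(e,1)=\|P_{W'}\delta_1\|^2=\dim_GW'\geq\rk_G\alpha\geq c.\qedhere
\]
\end{proof}

Apply the mass transport principle \eqref{MTP} to each $f_n$ and sum over $n$:
\[
\sum_{e\in Y/G}\ \sum_n\sum_{g\in G}f_n(e,g)=\sum_n\sum_{e\in Y}f_n(e,1).
\]
The left side is at most $|S|$, by Claim \ref{out}. Every essential index contributes at least $c$ to the right side, by Claim \ref{in}. So there are at most $|S|/c$ essential indices.

Choose $N\geq 1$ so that no index greater than $N$ is essential, and let $r\geq1$ bound the lengths of $\gamma_1,\dots,\gamma_N$. A cochain $\varphi$ as in the statement lies in $A_N=\bigcap_nA_n$, so it vanishes on every closed path. Then $\varphi=d\psi$, where $\psi(x)$ is the sum of $\varphi$ along any path from the identity to $x$.
\end{proof}

Fix this $r$. The next lemma is part (2) of the theorem.

\begin{lem}\label{detour}
Let $Q$ be a finite set of edges, and let $\gamma$ be a path whose endpoints $x,y$ lie in the same component of $X\setminus Q$. Then $x$ and $y$ are joined by a path in $(\gamma\cup N_r(Q))\setminus Q$.
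\end{lem}

\begin{proof}
Write $E=\gamma\cup N_r(Q)$, and let $K$ be the set of vertices that can be reached from $x$ using edges of $E\setminus Q$. Let $\varphi$ be the cochain that equals $d1_K$ on the edges of $Q$ and is zero elsewhere. Since $d1_K$ vanishes on $E\setminus Q$, we have $\varphi=d1_K$ on all of $E$.

A closed path of length at most $r$ either uses no edge of $Q$ or is contained in $E$. In both cases $\varphi$ vanishes on it. So Lemma \ref{local} gives $\varphi=d\psi$ for some $\psi$. As $\varphi$ is supported on $Q$, the function $\psi$ is constant on each component of $X\setminus Q$, and $\psi(x)=\psi(y)$. Summing along $\gamma\subset E$, we find
\[
1_K(y)-1_K(x)=\varphi(\gamma)=\psi(y)-\psi(x)=0 .
\]
Hence $y\in K$.
\end{proof}

It remains to prove part (3).

\begin{lem}\label{cutsets}
Every finite minimal cutset $\Pi$ of $X$ is $r$-connected.
\end{lem}

\begin{proof}
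Let $Q$ be an $r$-component of $\Pi$, and suppose that $Q\neq\Pi$. Then $X\setminus Q$ is connected, by minimality. Pick $e\in Q$. By Lemma \ref{detour} with $\gamma=e$, the endpoints of $e$ are joined by a path in $N_r(Q)\setminus Q$, and this set contains no edge of $\Pi$. So restoring $e$ does not change the components of $X\setminus\Pi$. Thus $\Pi\setminus\{e\}$ also disconnects $X$, contradicting minimality.
\end{proof}

\end{document}
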